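\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\fR{\mathbf{R}}
\def\pa{\partial}
\def\Var{\operatorname{Var}}
\def\dist{\operatorname{dist}}
\newcommand{\1}{{\mathbf{1}}}

\begin{document}

\title[The extreme particle at hard edge]{Edge scaling limit of the extreme particle for Coulomb gases at hard edge in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a Coulomb gas of $n$ particles in $\R^d$, $d\ge 2$, confined to the droplet of an external field which need not have any symmetry. At every temperature, we show that the distance from the hard edge to the nearest particle has exact order $1/n$, and that it becomes exponentially distributed after multiplication by the empirical density of the gas at the wall. The empirical density can be replaced by a deterministic one for most positions of the wall near the edge. This is also possible at the edge itself if $d=2$ and $\beta\le 2$, or if $d\geq 3$ and $\beta$ is small. The same results hold for the order statistics.
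\end{abstract}

\maketitle

\section{Introduction and results}

The law of the outermost eigenvalue of a large random normal matrix depends on how the spectrum is confined. With a free boundary, the spectral radius has Gumbel fluctuations. This was shown by Rider \cite{Rider} for the Ginibre ensemble and by Chafa\"i and P\'ech\'e \cite{CP} for a class of radial potentials. If a hard wall is placed along the boundary of the droplet, the fluctuations shrink to the order $1/n$, and Seo \cite{Seo} proved for radial potentials that they are exponential.

These eigenvalues form a planar Coulomb gas at inverse temperature $\beta=2$. The proof in \cite{Seo} uses both the determinantal structure and the rotational symmetry, which together turn the gap probability into a product of one-dimensional integrals. That paper asks what happens at the hard edge of a Coulomb gas in an arbitrary dimension.

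In this paper, we treat all dimensions $d\ge2$ and all $\beta>0$, and we drop the symmetry. The main step is to bound the density of the gas from above and from below \emph{on the wall}. Both bounds come from maximum principles which use the neutrality of the system.

\subsection{The Coulomb gas ensemble}
Let $g(x)=-\log|x|$ if $d=2$ and $g(x)=|x|^{2-d}$ if $d\ge3$, so that $-\Delta g=c_d\delta_0$ with $c_d>0$. Let $Q:\R^d\to\R$ be continuous, with $Q+2g\to+\infty$ at infinity. For a fixed $\beta>0$, the Coulomb gas confined to a compact set $S$ is the probability measure
\begin{equation}\label{gas}
d\P_n\propto\exp\Big\{-\beta n^{\frac2d-1}\Big(\sum_{i<j}g(x_i-x_j)+\frac n2\sum_{j=1}^nQ(x_j)\Big)\Big\}\prod_{j=1}^n\1_S(x_j)\,dx_j .
\end{equation}
The factor $n^{2/d-1}$ is the usual one, which keeps the temperature fixed on the scale $n^{-1/d}$ of the distance between particles; see \cite{Ser}. For $d=\beta=2$ the density is proportional to $\prod_{i<j}|x_i-x_j|^2e^{-n\sum Q(x_j)}$, as in the random normal matrix model. We write $\fR_{n,1}$ for the one-point function with respect to Lebesgue measure.

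\subsection{Droplets and potential theory}
The equilibrium measure $\sigma$ is the probability measure on $\R^d$ which minimizes $\iint g(x-y)\,d\sigma(x) d\sigma(y)+\int Q\,d\sigma$. Its support, the droplet, is compact, and
\begin{equation}\label{frostman}
2\,g*\sigma+Q\ \text{ is constant quasi-everywhere on the droplet;}
\end{equation}
see \cite{ST,Ser}. From now on $S$ is the droplet, and we call \eqref{gas} the \emph{hard edge ensemble}. Let $U$ be the unbounded component of $\R^d\setminus S$ and let $\Gamma=\pa U$ be the outer boundary. We assume throughout that
\begin{enumerate}
\item[(i)] $S$ is a compact domain with $C^2$ boundary, not necessarily connected;
\item[(ii)] $\sigma$ has a bounded density;
\item[(iii)] this density is bounded below by a positive constant on the part of $S$ near $\Gamma$.
\end{enumerate}
If $Q$ is of class $C^2$, the density is $\Delta Q/(2c_d)$ on $S$. Then (ii) is automatic, and (iii) says that $\Delta Q>0$ on $\Gamma$. The potentials $|x|^p$, $p\geq 2$, are examples in every dimension.

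\subsection{Main results}
Arrange the numbers $n\dist(x_j,\Gamma)$ in increasing order,
\[
\omega_n=\omega_n^{(1)}\le\omega_n^{(2)}\le\dots\le\omega_n^{(n)} .
\]
If $\Gamma$ is the sphere of radius $R_0$ about the origin, then $\omega_n=n(R_0-\max_j|x_j|)$ is the rescaled spectral radius. Put
\[
A=n^{1-1/d},\qquad N_n(t)=\#\{l:\omega_n^{(l)}\le t\},\qquad \kappa_n=\frac1n\int_\Gamma\fR_{n,1},
\]
where integrals over hypersurfaces are taken with respect to surface measure. The number $A$ is the order of the number of particles in the outermost layer of the gas. The limit laws are
\[
G_l(t)=e^{-t}\sum_{k=0}^{l-1}\frac{t^k}{k!},\qquad t\ge0 .
\]

\begin{thm}\label{thm:all}
Let $d\ge2$ and $\beta>0$. There are constants $0<c_*\le C_*<\infty$ such that, for large $n$, we have $c_*\le\kappa_n\le C_*$ and
\begin{equation}\label{tails}
e^{-C_*t}\le\P_n[\omega_n>t]\le e^{-c_*t},\qquad 0\le t\le A .
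\end{equation}
Let $T_n\to\infty$ with $T_n/A\to0$, and let $\Lambda_n=N_n(T_n)/T_n$ be the empirical density at the wall. Then the laws of $\Lambda_n$ are tight, all their limit points are supported in $[c_*,C_*]$, and
\[
\lim_{n\to\infty}\P_n[\Lambda_n\omega_n>t]=e^{-t},\qquad t\ge0 .
\]
More generally, for each $l$ the vector $(\Lambda_n\omega_n^{(1)},\dots,\Lambda_n\omega_n^{(l)})$ converges in distribution to the first $l$ points of a Poisson process of intensity one on $(0,\infty)$. In particular, $\P_n[\Lambda_n\omega_n^{(l)}>t]\to G_l(t)$.
\end{thm}

We shall see that $\E\Lambda_n=\kappa_n+o(1)$. The next two theorems replace $\Lambda_n$ by this deterministic scale. For $0\le u\le A$, let $\P_{n,u}$ be the ensemble \eqref{gas} with the wall $\Gamma$ moved inward by the distance $u/n$. Define $\kappa_n(u)$ in the same way as $\kappa_n=\kappa_n(0)$, using the one-point function of $\P_{n,u}$ on the new wall. It also lies in $[c_*,C_*]$. Fix $l\geq1$ and $t_0>0$, and set
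\[
\mathcal E_n(u)=\sup_{0\le t\le t_0}\Big|\P_{n,u}\big[\omega_n^{(l)}-u>t\big]-G_l\big(\kappa_n(u)\,t\big)\Big| .
\]

\begin{thm}\label{thm:most}
Let $d\ge2$ and $\beta>0$. There is a constant $C$ such that, for large $n$ and all $1\le T\le A$,
\[
\frac1T\int_0^T\mathcal E_n(u)\,du\le C\Big(\frac1T+\frac1{\sqrt A}\Big).
\]
\end{thm}

Thus, at every temperature, the exponential law with deterministic scale holds for all but a vanishing fraction of the walls within distance $T_n/n$ of $\Gamma$, however slowly $T_n$ tends to infinity.

\begin{thm}\label{thm:exact}
Suppose that $d=2$ and $0<\beta\le2$, or that $d\ge3$ and $0<\beta\le\beta_0$, where $\beta_0>0$ depends only on $d$ and $Q$. Then $\mathcal E_n(0)=O(A^{-1/2})$. In particular,
\[
\lim_{n\to\infty}\P_n[\kappa_n\omega_n^{(l)}>t]=G_l(t),\qquad t\ge0,
\]
and $\kappa_n\omega_n$ converges in distribution to the standard exponential law.
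\end{thm}

For random normal matrices, the scale can be read off from the work of Cronvall and Wennman \cite{CW}.

\begin{cor}\label{cor}
Let $d=\beta=2$. Assume that $Q$ is real-analytic, that it is strictly subharmonic near $S$, and that $\liminf_{z\to\infty}Q(z)/\log|z|>2$. Assume also that $\pa S$ consists of finitely many disjoint real-analytic Jordan curves, and that $2g*\sigma+Q$ is strictly larger off $S$ than on $S$. Then
\[
\lim_{n\to\infty}\P_n[\omega_n^{(l)}>t]=G_l(\kappa t),\qquad\kappa=\frac{\log2}{\pi}\int_\Gamma\pa\bar\pa Q\,|dz| .
\]
\end{cor}

\begin{rmk*}
For a radial potential, $\kappa=R_0\,\pa\bar\pa Q(R_0)\log4$. This is the constant in \cite[Theorems 1.2 and 1.3]{Seo}.
\end{rmk*}

\subsection{Gap probabilities}\label{sec:gap}
The proofs are carried out in microscopic units. We dilate space by $R=n^{1/d}$ and keep the names $S$, $U$, $\Gamma$, $x_j$ for the dilated objects. Let $\mu$ be $n$ times the image of $\sigma$. It has mass $n$, and its density, also written $\mu$, is bounded uniformly in $n$.

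Let $\tau$ be the signed distance to $\Gamma$, negative in $U$, and let $\Gamma_t=\{\tau=t\}$. By (i) and (iii), there are constants $c_0,\epsilon_0>0$ such that the following holds with $L=\epsilon_0R$. On $\{|\tau|<3L\}$ the function $\tau$ is $C^2$ with bounded Laplacian, and its level sets have area comparable to $R^{d-1}=A$. Moreover,
\[
\{0\le\tau<3L\}\subset S,\qquad \mu\ge c_0\ \text{ on }\{0\le\tau<3L\}.
\]

Write $u=As$ with $s\in[0,1]$, and $\Omega=\Omega_s=S\cap\{\tau\ge s\}$. By \eqref{frostman}, the measure $\P_{n,u}$ becomes
\[
d\P=\frac{e^{-\beta H}}{Z(s)}\,dx\quad\text{on }\Omega^n,\qquad H=\sum_{i<j}g(x_i-x_j)-\sum_j g*\mu(x_j),
\]
and the $\omega_n^{(l)}$ are the numbers $A\tau(x_j)$. We identify a finite configuration $Y$ with its counting measure, and set
\[
\phi_Y=g*(Y-\mu),\qquad r_Y=e^{-\beta\phi_Y}.
\]
Given the configuration $Y$ of the other particles, the density of $x_j$ is proportional to $r_Y\1_\Omega$. The correlation functions
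\[
\rho_k(x_1,\dots,x_k)=\frac{n!}{(n-k)!\,Z(s)}\int_{\Omega^{n-k}}e^{-\beta H}\,dx_{k+1}\cdots dx_n
\]
are defined by this formula for \emph{all} $x_1,\dots,x_k\in\R^d$, also behind the wall, and they are continuous. We put $\rho_0=1$, and $\rho_k=0$ for $k>n$. Their averages over level sets are
\[
m_k(t_1,\dots,t_k)=A^{-k}\int_{\Gamma_{t_1}\times\dots\times\Gamma_{t_k}}\rho_k,\qquad M_k(s)=m_k(s,\dots,s).
\]
Note that $\rho_k$ and $m_k$ depend on $s$, and that $M_1(s)=\kappa_n(As)$. By the coarea formula, $Z'(s)=-AM_1(s)Z(s)$. Hence
\begin{equation}\label{gap}
\P_n[\omega_n>t]=\frac{Z(t/A)}{Z(0)}=\exp\Big(-\int_0^t\kappa_n(u)\,du\Big),\qquad0\le t\le A .
\end{equation}

Below, $n$ is large, and $c,C$ denote positive constants which do not depend on $n$, $s$ or $k$. We pass from volume integrals to surface integrals by the following lemma.

\begin{lem}\label{lem:layer}
Let $v$ be continuous on $\{|\tau|<3\}$. Suppose that $\Delta v\ge-M$ there in the sense of distributions, and that $\int_{\{|\tau|<3\}}|v|\le MA$. Then $f(t)=A^{-1}\int_{\Gamma_t}v$ satisfies $|f|\le CM$ on $[-2,2]$. If also $|v|\le M$, then $f$ is Lipschitz on $[-2,2]$ with constant $CM$.
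\end{lem}

\begin{proof}
Let $f_1(t)=\int_0^tA^{-1}\big(\int_{\Gamma_{t'}}v\,\Delta\tau\big)dt'$, so that $|f_1|\le CM$. Test the inequality for $\Delta v$ against $\chi\circ\tau$, where $\chi\ge0$ is smooth with support in $(-3,3)$. Since $\Delta(\chi\circ\tau)=\chi''(\tau)+\chi'(\tau)\Delta\tau$, the coarea formula gives $(f-f_1)''\ge-CM$. Thus $f-f_1+CMt^2$ is a convex function on $(-3,3)$ with $L^1$ norm $O(M)$. Its size and its Lipschitz constant on $[-2,2]$ are therefore $O(M)$. If $|v|\le M$, then also $|f_1'|\le CM$.
\end{proof}

\subsection{Comments and related works}
\subsubsection{}
The results on the extreme particle at a hard wall that we know of for $d\geq2$ concern the determinantal case $d=\beta=2$. Besides \cite{Seo}, see \cite{AKS,GZ,Seo2} for other types of confinement. In that case, Cronvall and Wennman \cite{CW} removed the radial symmetry from the local scaling limit of the correlation kernel. We use their theorem only to identify the constant in Corollary \ref{cor}. For general $\beta$ and $d$, the wall $\Gamma$ marks the transition between the pushed and pulled phases, whose large deviations were studied in \cite{CFLV} with a different scaling of the temperature. In the planar bulk, decay of correlations at high temperature was proved by Boursier and Lebl\'e \cite{BL}.

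\subsubsection{}
The upper bound in Section \ref{sec:upper} builds on the isotropic averaging method of Thoma \cite{T1,T2}, who traces it to arguments of Lebl\'e and Lieb. For gases without a wall, he proved the subharmonicity of the correlation functions, used it to bound them, and obtained mixed Poisson limits in the planar bulk as $\beta\to0$. Here the averaging has to be done inside the container, which we achieve by sweeping the mass that leaves it back to the wall. The lower bound in Section \ref{sec:lower} rests on a second maximum principle, for a \emph{positive} exponential moment of the electric potential.

The auxiliary variance bound in Section \ref{sec:var} uses the Bochner method for particle systems \cite{BCDP}. Kondratiev, Kuna and Ohlerich \cite{KKO} observed that this method works when one minus the Boltzmann factor is positive definite. The version for a fixed number of particles, with a quadratic form having one positive direction, is an idea from the theory of Lorentzian polynomials \cite{ALOV,BH}.

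\subsubsection{}
We do not prove that $\Lambda_n-\kappa_n\to0$ at the wall $u=0$ for \emph{every} $\beta$. A nondegenerate limit of $\Lambda_n$ would describe the coexistence of states with different pressures on the wall. Theorem \ref{thm:most} shows that this can only happen for exceptional positions of the wall, but at low temperature we cannot exclude that $u=0$ is one of them. We also do not prove that $\kappa_n$ converges, except in Corollary \ref{cor}. Finally, assumption (ii) leaves out the potentials $|x|^p$ with $p<2$, which are covered by \cite{Seo} when $d=\beta=2$.

\section{Upper bounds for the correlation functions}\label{sec:upper}

Fix $a\ge3$ such that the ball $B_a=B_a(0)$ has volume $|B_a|\ge2/c_0$. Put $b=\1_{B_a}/|B_a|$ and $\tilde g=g*b$. The function $\tilde g$ is Lipschitz and bounded above. The difference $g-\tilde g$ is nonnegative and integrable, and it is bounded below by a positive constant on $B_1$. Since $\mu$ is bounded,
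\begin{equation}\label{mean}
\phi_Y(x)\ge b*\phi_Y(x)+c\,Y(B_1(x))-C,\qquad x\in\R^d .
\end{equation}
Near the wall, part of this average is taken outside $\Omega$. The first lemma corrects this. In Lemmas \ref{lem:kernel} and \ref{lem:hardy} the constants do not depend on $\beta$.

\begin{lem}\label{lem:kernel}
There are probability measures $\varpi_y$ on $\pa S$ for $y\notin S$, and measures $\nu_x$ on $S$ of mass at most $C$ for $x\in S$, with the following properties. The function
\[
K(x,y)=\1_\Omega(y)\,(b*\nu_x)(y)
\]
is a probability density in $y$, and every configuration $Y\subset S$ of at most $n$ points satisfies
\begin{align}
\phi_Y(y)&\ge\int\phi_Y\,d\varpi_y, && y\notin S,\label{sweep}\\
\phi_Y(x)&\ge\int K(x,y)\phi_Y(y)\,dy+c\,Y(B_1(x))-C, && x\in S.\label{kernel}
\end{align}
In particular $K\le C$.
\end{lem}

\begin{proof}
The function $\phi_Y$ is harmonic off $S$ and lower semicontinuous. It is bounded below on $\R^d$; for $d=2$ this uses $|Y|\le n$. Let $\varpi_y^0$ be the hitting distribution of $S$ for Brownian motion started at $y$. If $d=2$, it is a probability measure, and optional stopping gives \eqref{sweep} with $\varpi_y=\varpi^0_y$.

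If $d\ge3$, then $\phi_Y$ tends to $0$ at infinity, so again $\phi_Y(y)\ge\int\phi_Y\,d\varpi_y^0$. However, $\varpi_y^0$ may have mass less than one. We distribute the missing mass according to the normalized capacitary measure $\varpi_\infty$ of $S$. Its potential $g*\varpi_\infty$ is a positive constant on $S$, and $Y-\mu$ has nonpositive total mass. Hence $\int\phi_Y\,d\varpi_\infty\le0$, and \eqref{sweep} follows.

Now define a killed Markov chain on $S$. From $x$, choose $y$ uniformly in $B_a(x)$. If $y\in\Omega$, the chain is killed. If $y\in S\setminus\Omega$, it moves to $y$. If $y\notin S$, it moves to a point with law $\varpi_y$. Let $p$ be the transition kernel. By (i), $B_a(x)\cap\Omega$ contains a unit ball for every $x\in S$, so $p(x,S)\le1-a^{-d}$. Thus $\nu_x=\sum_{m\ge0}p^m(x,\cdot)$ has mass at most $a^d$, and $K(x,\cdot)$ is the density of the point $y$ at which the chain is killed. By \eqref{mean} and \eqref{sweep},
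\[
\phi_Y(x)\ge\int_\Omega b(y-x)\phi_Y(y)\,dy+\int\phi_Y(x')\,p(x,dx')+c\,Y(B_1(x))-C .
\]
We iterate this inequality, keeping the term $c\,Y(B_1(x))$ only in the first step. Since $\phi_Y$ is bounded below, we obtain \eqref{kernel} in the limit.
\end{proof}

Let $W$ be a set of $n-m$ distinct points of $S$, where $m\geq1$. Let $\E^W$ be the expectation for the law of $(x_1,\dots,x_m)\in\Omega^m$ with density proportional to $e^{-\beta H(W,x_1,\dots,x_m)}$. Write
\[
D_jF=F-\E^W[F\mid x_i,\ i\ne j].
\]
The next lemma is needed here only for $F=1$. The general case is used in Section \ref{sec:var}.

\begin{lem}\label{lem:hardy}
For every $x\in S$ and every bounded function $F$ on $\Omega^m$,
\[
\E^W\Big[F^2\sum_{j=1}^mK(x,x_j)\Big]\le C(1+\beta^{-1})\,\E^WF^2+C\sum_{j=1}^m\E^W(D_jF)^2 .
\]
\end{lem}

\begin{proof}
The left side is at most $CM$, where
\[
M=\sup_{z\in S}\E^W\Big[F^2\sum_jb(x_j-z)\Big]<\infty .
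\]
Fix $z\in S$ and a positive integer $q$. Let $\mathcal C_j$ be the event that $B_1(x_j)$ contains at least $q$ of the other particles $x_i$. Cover $B_a(z)$ by finitely many sets of diameter less than one. This shows that at most $Cq$ indices $j$ have $x_j\in B_a(z)$ while $\mathcal C_j$ fails.

Let $Y$ consist of $W$ and the $x_i$ with $i\ne j$. On $\mathcal C_j$, \eqref{kernel} and Jensen's inequality give
\[
r_Y(x_j)\le\delta\int K(x_j,y)\,r_Y(y)\,dy,\qquad\delta=e^{\beta(C-cq)} .
\]
The function $F_j=F-D_jF$ does not depend on $x_j$. Integrating first in $x_j$, we get
\[
\E^W\big[F_j^2\,b(x_j-z)\1_{\mathcal C_j}\big]\le\delta\,\E^W\big[F_j^2\,w(x_j)\big],\qquad w(y)=\int_\Omega b(x'-z)K(x',y)\,dx' .
\]
We have $w\le b*\nu$ for a measure $\nu$ on $S$ of mass at most $C$. Hence $w\le C$ and $\E^W[F^2\sum_jw(x_j)]\le CM$. Now use $F^2\le2F_j^2+2(D_jF)^2$ and $F_j^2\le2F^2+2(D_jF)^2$, sum over $j$, and take the supremum over $z$. The result is
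\[
M\le Cq\,\E^WF^2+C(1+\delta)\sum_j\E^W(D_jF)^2+C'\delta M
\]
with a constant $C'\geq1$. We can choose $q\le C(1+\beta^{-1})$ such that $C'\delta\le1/2$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:upper}
For $x\in\R^d$ and $W\in S^{k-1}$ we have $\rho_k(x,W)\le C^k$. Moreover, $\Delta\log\rho_1\ge-C$ on $\R^d$, and for $t,t'\in[0,2]^k$,
\begin{equation}\label{lip}
0\le m_k(t)\le C^k,\qquad|m_k(t)-m_k(t')|\le C^k\max_i|t_i-t_i'| .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $k\le n$ and that the points of $W$ are distinct. The function $\rho_k(\cdot,W)$ is an integral, with respect to a positive measure, of functions $r_Y$ with $Y\subset S$ and $|Y|=n-1$. For $x\in S$, \eqref{kernel}, Jensen's inequality and Lemma \ref{lem:hardy} with $F=1$ give
\[
\rho_k(x,W)\le C\int K(x,y)\rho_k(y,W)\,dy=C\rho_{k-1}(W)\,\E^W\sum_jK(x,x_j)\le C\rho_{k-1}(W).
\]
For $x\notin S$, \eqref{sweep} and Jensen's inequality give $\rho_k(x,W)\le\int\rho_k(\cdot,W)\,d\varpi_x$. The first claim follows by induction on $k$.

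Next, $\Delta\log r_Y=\beta c_d(Y-\mu)\ge-C$. Integrals of logarithmically subharmonic functions are logarithmically subharmonic. Applying this to the functions $r_Ye^{C|x|^2}$, we find $\Delta\log\rho_k(\cdot,W)\ge-C$. Consequently $\Delta\rho_k(\cdot,W)\ge-C\rho_k(\cdot,W)$. Now apply Lemma \ref{lem:layer} to $\rho_k(\cdot,W)$ and integrate over $W$. This gives the Lipschitz bound in the first variable, and \eqref{lip} follows by symmetry.
\end{proof}

\section{Proof of Theorem \ref{thm:all}}\label{sec:lower}

We first show that the gas does not withdraw from the wall. Let $X=\{x_1,\dots,x_n\}$ and fix a point $y\in\Gamma_{2a}$. Define
\[
\xi(x)=b*\phi_X(x)-b*\phi_X(y)+\tilde g(x-y),\qquad\Psi(x)=\E\,e^{\alpha\xi(x)},\qquad\alpha=2^{-d}\beta .
\]
The last term in $\xi$ compensates for the logarithmic fluctuations of the potential in the plane.

\begin{lem}\label{lem:psi}
We have $\Psi\le C$ on $\{\tau\le L\}$, uniformly in $y$.
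\end{lem}

\begin{proof}
We begin with the estimate
\begin{equation}\label{source}
\E\big[e^{\alpha\xi(x)}\,(b*X)(x)\big]\le C\,(b*\1_\Omega)(x),\qquad x\in\R^d .
\end{equation}
The left side equals $n\E[e^{\alpha\xi(x)}b(x-x_1)]$. Let $Y=X\setminus\{x_1\}$ and suppose that $|x-x_1|<a$. Since $\tilde g$ is Lipschitz and bounded above,
\[
\tilde g(x-x_1)-\tilde g(y-x_1)+\tilde g(x-y)\le C .
\]
Therefore $\xi(x)\le b*\phi_Y(x)-b*\phi_Y(y)+C$.

The ball $B_a(x)$ lies in $B_{2a}(x_1)$ and fills the fraction $2^{-d}$ of it. Take the uniform distribution on $B_{2a}(x_1)$ and translate the part lying in $B_a(x)$ onto $B_a(y)$. We obtain a probability measure $\pi_{x_1}$ which does not depend on $Y$. Since $\Delta\phi_Y\le C$,
\begin{align*}
2^{-d}\big(b*\phi_Y(x)-b*\phi_Y(y)\big)&=\frac1{|B_{2a}|}\int_{B_{2a}(x_1)}\phi_Y-\int\phi_Y\,d\pi_{x_1}\\
&\le\phi_Y(x_1)+C-\int\phi_Y\,d\pi_{x_1}.
\end{align*}
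By Jensen's inequality, $e^{\alpha\xi(x)}r_Y(x_1)\le C\int r_Y\,d\pi_{x_1}$. Multiply by $ne^{-\beta H(Y)}/Z(s)$ and integrate over $Y$. This gives
\[
n\E\big[e^{\alpha\xi(x)}b(x-x_1)\big]\le C\int_\Omega b(x-x_1)\Big(\int\rho_1\,d\pi_{x_1}\Big)dx_1 .
\]
By Lemma \ref{lem:upper}, $\rho_1\le C$ on all of $\R^d$, and \eqref{source} follows.

Next, $\Delta\xi=c_d\big(b*\mu-b(\cdot-y)-b*X\big)$. On $B_a(y)$ we have $b*\mu\ge c_0\geq 2/|B_a|$, so $b(\cdot-y)\le\frac12b*\mu$ everywhere. From $\Delta e^{\alpha\xi}\ge\alpha e^{\alpha\xi}\Delta\xi$ and \eqref{source} we get
\[
\Delta\Psi\ge c\,(b*\mu)\Psi-C\,b*\1_\Omega .
\]
On $\{\tau<2L\}$ we have $b*\1_\Omega\le c_0^{-1}b*\mu$. Choose a large constant $C_1$ and put $V=\max(\Psi-C_1,0)$. By Kato's inequality,
\begin{equation}\label{V}
\Delta V\ge c\,(b*\mu)V\ \text{ on }\{\tau<2L\},\qquad\Delta V\ge-C\ \text{ on }\R^d .
\end{equation}

We claim that $V$ attains its supremum over $\{\tau\le L\}$. If $d=2$, then $\Psi\to0$ at infinity. If $d\ge3$, then $\xi$ has a limit $\xi(\infty)$, uniformly in $X$. The mean of $\xi$ over a large sphere exceeds $\xi(\infty)$, because the charge $X-\mu+\delta_y$ has total mass one. By Jensen's inequality, $\Psi$ takes a value at least $\Psi(\infty)$ on that sphere. This proves the claim.

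Since $V$ is subharmonic in $\{\tau<2L\}$, this supremum $V_0$ is attained at some point $x_0\in\Gamma_L$. The set $\{\tau\ge L\}$ has diameter $O(R)$, so the second inequality in \eqref{V} gives $V\le V_0+CR^2$ on $\R^d$. On the other hand, $\Delta V\ge cV$ in $B_{L/2}(x_0)$. The means of $V$ over spheres about $x_0$ in this ball are at least $V_0$. By Green's formula, the mean over $\pa B_{L/2}(x_0)$ is then at least $V_0(1+cR^2)$. Thus $cR^2V_0\le CR^2$, which proves the lemma.
\end{proof}

\begin{lem}\label{lem:lower}
We have $M_1(s)\ge c$ for all $s\in[0,1]$.
\end{lem}

\begin{proof}
Let $\psi=\E\,b*\phi_X$, so that $\Delta\psi=c_d\,b*(\mu-\rho_1\1_\Omega)$. Fix $y\in\Gamma_{2a}$ and $h\ge a$. In the next two displays the constants do not depend on $h$, provided that $n$ is large in terms of $h$. By Lemma \ref{lem:psi} and Jensen's inequality,
\[
\psi(x)-\psi(y)\le C-\tilde g(x-y)\le C+\log h,\qquad|x-y|=h .
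\]
The ball $B_{h/2}(y)$ contains a ball of radius $h/4$ on which $b*\mu\ge c_0$. Green's formula therefore gives
\begin{align*}
C+\log h&\ge\int_{B_h(y)}\big(g(x-y)-g(h)\big)\,b*(\mu-\rho_1\1_\Omega)(x)\,dx\\
&\ge h^2\Big(c-C\sup_{B_{2h}(y)}\rho_1\Big).
\end{align*}
We now fix $h$ large enough. Then there is a point $x_0\in B_{2h}(y)$ with $\rho_1(x_0)\ge c$.

By Lemma \ref{lem:upper}, $\log\rho_1\le C$ and $\Delta\log\rho_1\ge-C$. The mean value inequality on $B_{6h}(x_0)$ yields $\int_{B_{4h}(y)}|\log\rho_1|\le C$. The layer $\{|\tau|<3\}$ is covered by $O(A)$ such balls $B_{4h}(y)$. Hence Lemma \ref{lem:layer} applies to $\log\rho_1$ and gives $\int_{\Gamma_s}\log\rho_1\ge-CA$. Jensen's inequality on $\Gamma_s$ completes the proof.
\end{proof}

For an interval $I$, let $N(I)$ be the number of particles with $A(\tau(x_j)-s)\in I$, and let $N(t)=N([0,t])$. Write $(N)_k=N(N-1)\cdots(N-k+1)$. Let $I_1,\dots,I_p$ be disjoint intervals in $[0,T]$, where $T\le A$, and let $k=k_1+\dots+k_p$. By the coarea formula and \eqref{lip},
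\begin{align}\label{moments}
\E\prod_{i=1}^p(N(I_i))_{k_i}&=\int_{I_1^{k_1}\times\dots\times I_p^{k_p}}m_k\Big(s+\frac{t_1}A,\dots,s+\frac{t_k}A\Big)dt\\
&=\Big(M_k(s)+O\big(C^kT/A\big)\Big)\prod_{i=1}^p|I_i|^{k_i}.\nonumber
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:all}]
By Lemmas \ref{lem:upper} and \ref{lem:lower}, we can choose $c_*$ and $C_*$ such that $M_1(s)\ge c_*$ and $M_k(s)\le C_*^k$ for all $k$ and $s$. Then $c_*\le\kappa_n(u)\le C_*$, and \eqref{tails} follows from \eqref{gap}.

Now let $s=0$. Every subsequence has a further subsequence along which $M_k(0)$ converges to some $M_k^\infty\le C_*^k$ for all $k$. We work along this subsequence. Take disjoint intervals $I_1,\dots,I_p\subset[0,t_0]$, and apply \eqref{moments} to them together with $I_0=(t_0,T_n]$. The power $N(I_0)^j$ differs from $(N(I_0))_j$ by factorial powers of lower order, and all moments of $N(t_0)$ are bounded. Therefore
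\begin{equation}\label{joint}
\E\Big[\Lambda_n^j\prod_{i=1}^p(N(I_i))_{k_i}\Big]\to M^\infty_{j+k_1+\dots+k_p}\prod_{i=1}^p|I_i|^{k_i},\qquad j\geq0 .
\end{equation}
Taking all $k_i=0$, we see that $\Lambda_n$ converges in distribution to a random variable $\Lambda\in[0,C_*]$ with moments $M_j^\infty$.

Let $\gamma_1<\gamma_2<\cdots$ be a Poisson process of intensity one, independent of $\Lambda$. The limits in \eqref{joint} are the joint moments of $\Lambda$ and the counts of the process $\{\gamma_i/\Lambda\}$, which is empty if $\Lambda=0$. These variables have exponential moments of all orders, so their moments determine their joint law. Hence $\Lambda_n$ and the counts $N(I_i)$ converge jointly to them. In particular, \eqref{tails} gives $\E e^{-t\Lambda}\le e^{-c_*t}$ for all $t>0$, which forces $\Lambda\ge c_*$ almost surely. Since $\{\omega_n^{(i)}>t\}=\{N(t)<i\}$, we conclude that
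\[
(\Lambda_n,\omega_n^{(1)},\dots,\omega_n^{(l)})\to(\Lambda,\gamma_1/\Lambda,\dots,\gamma_l/\Lambda)
\]
in distribution. Thus $(\Lambda_n\omega_n^{(i)})_{i\le l}$ converges to $(\gamma_i)_{i\le l}$. This limit does not depend on the subsequence.
\end{proof}

\section{Order statistics with a deterministic scale}\label{sec:order}

In this section and the next, we write $\Lambda=N(\sqrt A)/\sqrt A$ for the empirical density at the wall $\Gamma_s$. By \eqref{moments},
\begin{equation}\label{meanvar}
\E\Lambda=M_1(s)+O(A^{-1/2}),\qquad\Var\Lambda=M_2(s)-M_1(s)^2+O(A^{-1/2}),
\end{equation}
uniformly in $s\in[0,1]$.

\begin{lem}\label{lem:poisson}
We have $\mathcal E_n(As)\le C(\Var\Lambda+A^{-1/2})$, where $C$ may depend on $l$ and $t_0$.
\end{lem}

\begin{proof}
Let $0<t\le t_0$, let $z$ be a complex number with $|z|=1$, and put $w=t(z-1)$. For $0<T\le A$, the binomial theorem and \eqref{moments} give
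\[
\E\Big(1+\frac wT\Big)^{N(T)}=\sum_{k\ge0}\frac{w^k}{k!}\,\frac{\E(N(T))_k}{T^k}=\sum_{k\ge0}\frac{w^k}{k!}M_k(s)+O(T/A).
\]
Comparing $T=t$ with $T=\sqrt A$, we find
\[
\E z^{N(t)}=\E e^{w'\Lambda}+O(A^{-1/2}),\qquad w'=\sqrt A\,\log\big(1+w/\sqrt A\big)=w+O(A^{-1/2}).
\]
The number $1+w/\sqrt A$ is a convex combination of $1$ and $z$, so $\operatorname{Re}w'\le0$. As $\Lambda\geq0$, Taylor's formula gives $|\E e^{w'\Lambda}-e^{w'\E\Lambda}|\le\frac12|w'|^2\Var\Lambda$. By \eqref{meanvar},
\[
\E z^{N(t)}=e^{tM_1(s)(z-1)}+O\big(\Var\Lambda+A^{-1/2}\big).
\]
Cauchy's formula on the unit circle gives the same error for the coefficients of $z^0,\dots,z^{l-1}$. Their sum is $\P[N(t)<l]$ on the left and $G_l(tM_1(s))$ on the right.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:most}]
Fix $t$ and differentiate $m_1(t)$ with respect to the position $s$ of the wall. The coarea formula gives $\pa_s\big(Z(s)m_1(t)\big)=-AZ(s)m_2(t,s)$. Since $Z'(s)=-AZ(s)m_1(s)$, we obtain
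\[
\pa_sm_1(t)=-A\big(m_2(t,s)-m_1(t)m_1(s)\big).
\]
The right side is jointly continuous in $(t,s)$. By \eqref{lip}, $m_1(t)$ is Lipschitz in $t$ with constant $C$. Hence $M_1$ is Lipschitz, and
\[
\big|M_1'(s)+A\big(M_2(s)-M_1(s)^2\big)\big|\le C\quad\text{for almost every }s\in[0,1].
\]
Integrate over $[0,T/A]$ and use $0\le M_1\le C_*$. This yields
\[
\int_0^{T/A}\big(M_2(s)-M_1(s)^2\big)\,ds\le\frac CA .
\]
By Lemma \ref{lem:poisson} and \eqref{meanvar},
\[
\frac1T\int_0^T\mathcal E_n(u)\,du\le\frac{CA}T\int_0^{T/A}\big(M_2(s)-M_1(s)^2\big)\,ds+\frac C{\sqrt A}\le\frac CT+\frac C{\sqrt A}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:exact}}\label{sec:var}

It remains to bound $\Var\Lambda$ for $s=0$. Put $J(x,y)=e^{-\beta g(x-y)}$. In Lemmas \ref{lem:form} and \ref{lem:var} the constants do not depend on $\beta$.

\begin{lem}\label{lem:form}
Let $\epsilon=0$ if $d=2$ and $\beta\le2$. Let $\epsilon=C_d\,\beta^{d/(d-2)}$, with a suitable constant $C_d$, if $d\ge3$. For bounded functions on $\Omega$, define
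\[
\mathcal B(v,v')=\iint J(x,y)v(x)v'(y)\,dx\,dy-\epsilon\int vv' .
\]
Then $\mathcal B(v,v)\le0$ whenever $\int v=0$.
\end{lem}

\begin{proof}
For $d=2$ we have $J(x,y)=|x-y|^\beta$, and the claim is Schoenberg's theorem that this kernel is conditionally negative definite for $0<\beta\le2$ \cite{Sch}.

Let $d\ge3$. The function $h=1-e^{-g}$ is smooth and vanishes at infinity. Its Laplacian is $-p$, where $p=e^{-g}|\nabla g|^2$ is positive, radial and integrable. Thus $\hat h(\zeta)=\hat p(\zeta)/|\zeta|^2$. Since $\hat p$ is real, bounded, and positive near the origin, $\hat h\ge-C_d$. Now $1-J(x,y)=h((x-y)/\ell)$ with $\ell=\beta^{1/(d-2)}$. By Plancherel's formula, $\iint(1-J)\,v(x)v(y)\,dx\,dy\ge-C_d\ell^d\int v^2$, which is the claim.
\end{proof}

\begin{lem}\label{lem:var}
In the cases listed in Theorem \ref{thm:exact}, every bounded function $\varphi$ satisfies
\[
\Var\sum_j\varphi(x_j)\le2\,\E\sum_j\varphi(x_j)^2 .
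\]
\end{lem}

\begin{proof}
The operators $D_j$ are orthogonal projections in $L^2(\P)$. Their sum $\mathcal L$ is a bounded nonnegative operator on the symmetric functions, and its kernel consists of the constants. We shall prove that
\begin{equation}\label{bochner}
\sum_{j=2}^n\E[D_1F\,D_jF]\ge-\tfrac12\,\E(D_1F)^2
\end{equation}
for every bounded symmetric $F$. By symmetry and density, this gives $\mathcal L^2\ge\frac12\mathcal L$. The spectrum of $\mathcal L$ then avoids $(0,\frac12)$, and so $\Var F\le2\sum_j\E(D_jF)^2$. For $F=\sum_j\varphi(x_j)$ we have $\E(D_jF)^2\le\E\varphi(x_j)^2$, and the lemma follows.

To prove \eqref{bochner}, condition on $Y=\{x_3,\dots,x_n\}$ and write $r=r_Y\1_\Omega$. The pair $(x_1,x_2)$ has density $z^{-1}J(x_1,x_2)r(x_1)r(x_2)$, where $z$ is the normalizing constant. Subtracting a function of $Y$ from $F$, we may assume that $\E^YF=0$. Put
\[
f(x_1)=\E^Y[F\mid x_1],\qquad G=F-f(x_1)-f(x_2).
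\]
Then $D_1F=G+f(x_1)$ and $D_2F=G+f(x_2)$. The function $D_2F$ is orthogonal to $f(x_1)$, so $\E^Y[Gf(x_1)]=-\E^Y[f(x_1)f(x_2)]$, and likewise with $x_1$ and $x_2$ exchanged. Therefore
\begin{equation}\label{pair}
\E^Y[D_1F\,D_2F]=\E^YG^2-\E^Y[f(x_1)f(x_2)].
\end{equation}

Suppose that $\mathcal B(r,r)>0$. By Lemma \ref{lem:form}, the quadratic polynomial $t\mapsto\mathcal B(fr-tr,fr-tr)$ is nonpositive at $t=\int fr/\int r$, so its discriminant is nonnegative. Also, $\E^Yf(x_1)=0$ means that $\mathcal B(fr,r)=-\epsilon\int fr^2$. Thus
\begin{equation}\label{reverse}
\mathcal B(fr,fr)\,\mathcal B(r,r)\le\mathcal B(fr,r)^2\le\epsilon^2\int f^2r^2\int r^2 .
\end{equation}
If $d=2$, then $\mathcal B(r,r)=z>0$ and $\epsilon=0$. So $\E^Y[f(x_1)f(x_2)]\le0$, and \eqref{pair} proves \eqref{bochner}.

Now let $d\ge3$ and $\beta\le1$. Since $K(x,\cdot)$ is a probability density bounded by $C$, we have $\int K(x,y)g(x-y)\,dy\le C$. Together with \eqref{kernel} and Jensen's inequality, this gives
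\[
r(x)\le C\int K(x,y)J(x,y)r(y)\,dy,\qquad x\in\Omega .
\]
It follows that
\[
\int r^2\le Cz,\qquad\int f^2r^2\le Cz\,\E^Y\big[K(x_1,x_2)f(x_1)^2\big].
\]
For small $\beta$ we therefore have $\mathcal B(r,r)=z-\epsilon\int r^2\ge\epsilon\int r^2>0$. By \eqref{reverse}, $\mathcal B(fr,fr)\le\epsilon\int f^2r^2$. Using $f(x_1)=D_1F-G$ and $K\le C$, we get
\[
\E^Y[f(x_1)f(x_2)]\le\frac{2\epsilon}z\int f^2r^2\le C\epsilon\,\E^Y\big[K(x_1,x_2)(D_1F)^2\big]+C\epsilon\,\E^YG^2 .
\]
Moreover $D_2D_1F=D_2G$, so $\E^YG^2\ge\E^Y(D_2D_1F)^2$. We insert these bounds in \eqref{pair}, take expectations, and repeat with $x_j$ in place of $x_2$. For small $\beta$,
\[
\sum_{j\ge2}\E[D_1F\,D_jF]\ge\frac12\sum_{j\ge2}\E(D_jD_1F)^2-C\epsilon\,\E\Big[(D_1F)^2\sum_{j\ge2}K(x_1,x_j)\Big].
\]
Apply Lemma \ref{lem:hardy} to the function $D_1F$, with $W=\{x_1\}$ and $x=x_1$. The right side is at least
\[
\Big(\frac12-C\epsilon\Big)\sum_{j\ge2}\E(D_jD_1F)^2-\frac{C\epsilon}\beta\,\E(D_1F)^2 .
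\]
Since $\epsilon/\beta=C_d\,\beta^{2/(d-2)}$ tends to $0$ with $\beta$, this proves \eqref{bochner} for $\beta\le\beta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
By Lemma \ref{lem:var} and \eqref{meanvar},
\[
\Var\Lambda=\frac{\Var N(\sqrt A)}A\le\frac{2\,\E N(\sqrt A)}A\le\frac C{\sqrt A}.
\]
Lemma \ref{lem:poisson} gives $\mathcal E_n(0)=O(A^{-1/2})$. The limit law follows because $\kappa_n\ge c_*$ and $t_0$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We return to the original units. Under the stated hypotheses, the soft/hard edge theorem in \cite[Section 1.2]{CW}, evaluated on the diagonal at the boundary point, says that for each $z\in\pa S$,
\[
\lim_{n\to\infty}\frac{\pi\,\fR_{n,1}(z)}{n\,\pa\bar\pa Q(z)}=\int_{-\infty}^0\frac{e^{-t^2/2}}{\int_t^\infty e^{-x^2/2}\,dx}\,dt=\log2 .
\]
By Lemma \ref{lem:upper}, $\fR_{n,1}\le Cn$. Dominated convergence gives $\kappa_n\to\kappa$, and Theorem \ref{thm:exact} applies.
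\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS}
Y.~Ameur, N.-G. Kang, and S.-M. Seo.
\newblock On boundary confinements for the Coulomb gas.
\newblock arXiv:1909.12403.

\bibitem{ALOV}
N.~Anari, K.~Liu, S.~Oveis~Gharan, and C.~Vinzant.
\newblock Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid.
\newblock {\em Ann. of Math. (2)}, 199:259--299, 2024.

\bibitem{BCDP}
A.-S. Boudou, P.~Caputo, P.~Dai~Pra, and G.~Posta.
\newblock Spectral gap estimates for interacting particle systems via a Bochner-type identity.
\newblock {\em J. Funct. Anal.}, 232:222--258, 2006.

\bibitem{BL}
J.~Boursier and T.~Lebl\'e.
\newblock Existence of a fluid phase for the two-dimensional one-component plasma.
\newblock arXiv:2611.17174.

\bibitem{BH}
P.~Br\"and\'en and J.~Huh.
\newblock Lorentzian polynomials.
\newblock {\em Ann. of Math. (2)}, 192:821--891, 2020.

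\bibitem{CP}
D.~Chafa\"i and S.~P\'ech\'e.
\newblock A note on the second order universality at the edge of Coulomb gases on the plane.
\newblock {\em J. Stat. Phys.}, 156:368--383, 2014.

\bibitem{CW}
J.~Cronvall and A.~Wennman.
\newblock A direct approach to soft and hard edge universality for random normal matrices.
\newblock arXiv:2511.18628.

\bibitem{CFLV}
F.~D. Cunden, P.~Facchi, M.~Ligab\`o, and P.~Vivo.
\newblock Universality of the third-order phase transition in the constrained Coulomb gas.
\newblock {\em J. Stat. Mech.: Theory Exp.}, 053303, 2017.

\bibitem{GZ}
D.~Garc\'ia-Zelada.
\newblock Edge fluctuations for random normal matrix ensembles.
\newblock arXiv:1812.11170.

\bibitem{KKO}
Yu.~Kondratiev, T.~Kuna, and N.~Ohlerich.
\newblock Spectral gap for Glauber type dynamics for a special class of potentials.
\newblock arXiv:1103.5079.

\bibitem{Rider}
B.~Rider.
\newblock A limit theorem at the edge of a non-Hermitian random matrix ensemble.
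\newblock {\em J. Phys. A}, 36:3401--3409, 2003.

\bibitem{ST}
E.~B. Saff and V.~Totik.
\newblock {\em Logarithmic potentials with external fields}.
\newblock Springer-Verlag, Berlin, 1997.

\bibitem{Sch}
I.~J. Schoenberg.
\newblock Metric spaces and positive definite functions.
\newblock {\em Trans. Amer. Math. Soc.}, 44:522--536, 1938.

\bibitem{Seo}
S.-M. Seo.
\newblock Edge scaling limit of the spectral radius for random normal matrix ensembles at hard edge.
\newblock arXiv:1508.06591.

\bibitem{Seo2}
S.-M. Seo.
\newblock Edge behavior of two-dimensional Coulomb gases near a hard wall.
\newblock arXiv:2010.08818.

\bibitem{Ser}
S.~Serfaty.
\newblock Lectures on Coulomb and Riesz gases.
\newblock arXiv:2407.21194.

\bibitem{T1}
E.~Thoma.
\newblock Overcrowding and separation estimates for the Coulomb gas.
\newblock {\em Commun. Pure Appl. Math.}, 77:3227--3276, 2024.

\bibitem{T2}
E.~Thoma.
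\newblock A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits.
\newblock arXiv:2501.02733.

\end{thebibliography}

\end{document}
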